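\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf A}\newcommand{\Q}{\mathbf Q}\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}\newcommand{\T}{\mathbf T}\newcommand{\bO}{\mathbf O}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\q}{\mathfrak q}\newcommand{\ur}{\cO^{\rm ur}}
\newcommand{\ot}{\otimes}\newcommand{\lam}{\lambda}\newcommand{\Nq}{{\rm N}q}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sel}{Sel}
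\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\ev}{ev}

\title[Endoscopic congruences and Selmer groups]{Endoscopic congruences and the structure of Rankin--Selberg Selmer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\Pi_1,\Pi_2$ be conjugate self-dual cuspidal representations of $\GL_a$ and $\GL_{a-1}$ over a CM field with interlacing weights. Under a large image hypothesis, we compute all elementary divisors of the $p$-primary Bloch--Kato Selmer group attached to $L(1,\Pi_1\times\Pi_2^\vee)$ from the ring class twists of this value. No ordinarity or other local condition at $p$ is imposed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{AK} and \cite{BDSP}, congruences between Yoshida lifts and stable Siegel forms were used to construct classes in the Selmer group attached to the near-central value of the convolution of two modular forms. Such arguments need two non-vanishing results modulo $p$, one for the lift and one for an auxiliary $L$-value. Hsieh and Namikawa \cite{HN} proved the first with this application in view. Both are hard to obtain in higher rank, and the method only bounds the Selmer group from below. In this paper we (i) set up a method of endoscopic congruences in arbitrary rank which needs no non-vanishing modulo $p$; (ii) show that it gives the exact order of the Selmer group, and even its structure.

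We need some notation for the statement. Let $E$ be a CM field with maximal real subfield $F$, let $a\geq2$ and put $n=2a-1$. Let $\Pi_1$ and $\Pi_2$ be conjugate self-dual cuspidal representations of $\GL_a(\A_E)$ and $\GL_{a-1}(\A_E)$. We assume that at each infinite place their parameters are $\bigoplus_j(z/\bar z)^{k_j}$ and $\bigoplus_j(z/\bar z)^{l_j}$, with integers
\begin{equation}\label{I}\tag{I}
k_1>l_1>k_2>\dots>l_{a-1}>k_a .
\end{equation}
Put $L(s,\psi)=L(s,\Pi_1\times\Pi_2^\vee\ot\psi)$, without archimedean factors. The value $L(1):=L(1,\mathbf 1)$ is critical and nonzero. Fix a prime $p$ and an isomorphism $\C\simeq\overline\Q_p$. Let $\cK/\Q_p$ be a sufficiently large finite extension, with integers $\cO$, uniformizer $\lam$ and residue field $k$. Let $\rho_i$ be the representation of $G_E$ over $\cO$ with $L(s,\rho_i)=L(s,\Pi_i)$, and put
\[T=\rho_1\ot\rho_2^\vee,\qquad V=T\ot\cK,\qquad \bar V=T/\lam,\qquad \Sel=H^1_f(E,V/T).\]
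This is the Selmer group which the Bloch--Kato conjecture relates to $L(1)$.

Fix a sufficiently large finite set $S$ of primes of $F$ (see \S\ref{SS:primes} and \S\ref{SS:lift}). For $N\geq1$, let $\cP_N$ be the set of primes $q=\q\bar\q\notin S$ split in $E$ with the following two properties. First, there is a cyclic ring class extension $E_q/E$ of degree $p^N$ which is totally ramified above $q$, unramified elsewhere, and split above $S$. Second, $(\bar\rho_1\oplus\bar\rho_2)({\rm Frob}_\q)$ has distinct eigenvalues. For a finite set $Q\subset\cP_N$, put $\Gamma_Q=\prod_{q\in Q}\Gal(E_q/E)$ and define the Mazur--Tate element $\theta_Q\in\overline\Q_p[\Gamma_Q]$ by
\begin{equation}\label{theta}
\theta_Q(\psi)=L^Q(1,\psi)/L(1)\quad\text{for all characters $\psi$ of }\Gamma_Q .
\end{equation}
The superscript means that the Euler factors above $Q$ are removed. Choose generators $1+Y_q$ of the factors of $\Gamma_Q$ and write $\theta_Q$ as a polynomial of degree $<p^N$ in each $Y_q$. Let $\partial_i(N)$ be the infimum of $\ord_\lam$ on the coefficients of total degree $\leq i$ of all $\theta_Q$ with $Q\subset\cP_N$ and $\sharp Q\leq i$.

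\begin{thmA}
Assume \eqref{I} and the following conditions:
\begin{enumerate}
\item $p>n$;
\item $G_{E(\mu_p)}$ acts absolutely irreducibly on $\bar V$ and contains an element acting by a scalar $\neq1$, and no two of the $\F_p[G_E]$-modules $\bar V,\bar V(1),\bar V^\vee,\bar V^\vee(1)$ have a common constituent;
\item for $j=0,1$ there is $\gamma_j\in G_{E(\mu_p)}$ such that $\bar\rho_1(\gamma_j)$ and $\bar\rho_2(\gamma_j)$ are regular semisimple with exactly $j$ common eigenvalues.
\end{enumerate}
Then $\Sel$ is finite. Write $\Sel\simeq\bigoplus_{j\geq1}\cO/\lam^{d_j}$ with $d_1\geq d_2\geq\dots\geq0$. For every $i\geq 1$ and all large $N$,
\[\partial_i(N)=-(d_1+\dots+d_i).\]
\end{thmA}

The prime $p$ may be non-ordinary, and it may ramify in $E$, $\Pi_1$ and $\Pi_2$. Symmetric powers of modular forms give examples for every $a$ (Remark \ref{R:ex}). Modular symbols provide a period $\Omega$, independent of $p$, such that $L(1)/\Omega$ is algebraic and every $L(1)\theta_Q/\Omega$ is integral (Lemma \ref{L:MT}). Hence Theorem A has the following consequence.

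\begin{corB}
Under the same hypotheses,
\[{\rm length}_\cO\Sel=\ord_\lam(L(1)/\Omega)-\mu,\qquad \mu:=\lim_{i}\lim_{N}\partial_i(N)+\ord_\lam(L(1)/\Omega)\geq0 .\]
In particular, $\Sel=0$ for all but finitely many $p$ satisfying {\rm(1)--(3)}.
\end{corB}

Here $\lam^\mu$ is the common divisor, in the limit, of the coefficients of the integral Mazur--Tate elements. So the order of $\Sel$ is given exactly by $L(1)$ divided by the optimal period $\lam^\mu\Omega$. We do not compare this period with the motivic period and the Tamagawa factors, and thus we do not prove the Bloch--Kato formula in its motivic form. Note also that \eqref{I} does not include the ranks $(2,2)$ of Yoshida lifts.

Structure theorems of this kind go back to Kolyvagin. For elliptic curves they are due to Kurihara \cite{Ku} and Kim \cite{Ki}, and rest on Kato's Euler system. The results in arbitrary rank closest to ours concern the vanishing or non-vanishing of rational Selmer groups: see \cite{LTXZZ} and \cite{Wa} for central values and \cite{NT1}, \cite{Th} for adjoint representations. Yoshida congruences in ordinary families are studied in \cite{HP}. We know of no earlier formula for the order of $\Sel$ for general $a$.

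We deduce Theorem A from a main conjecture (Theorem \ref{T:main}) over a power series ring, obtained from the rings $\cO[\Gamma_Q]$ by letting $N\to\infty$. The representations $\Pi_1\psi_1\boxplus\Pi_2\psi_2$ descend to a definite unitary group. By the Ichino--Ikeda formula, the square of their period against a fixed form on a smaller group has the shape $\cL_1(\psi_1)\cL_2(\psi_2)/L(1,\psi_1/\psi_2)$. Its denominator is bounded by congruences, hence by a Selmer group. A divisor in the variable $\psi_1/\psi_2$ cannot cancel against the numerator, so one nonzero period in characteristic zero suffices for one divisibility. For the other, we add a prime whose Euler factor vanishes modulo $\lam$. If the divisibility were strict, the new Selmer determinant would factor in a way that its initial form forbids.

Several ideas are borrowed. The separation of variables is that of Hida and Tilouine \cite{HT} for Hecke characters, and the passage from congruences to Selmer classes is Ribet's method in the form of \cite{BC}. The Ichino--Ikeda formula for isobaric representations was related to periods in \cite{GL}. Our limits are in the spirit of Taylor--Wiles patching, of \cite{Sw}, and of the horizontal $p$-adic $L$-functions of \cite{KN}. Horizontal main conjectures for abelian characters appear in \cite{Km}, and Selmer determinants in limiting tame variables appear in \cite{Op}. That congruences can replace Euler systems is a theme of Urban \cite{Ur}. The control of pairings by commutators of Frobenius elements is familiar from R\'edei symbols and \cite{Sm}.

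After the preliminaries in \S\ref{S:not}, we study the endoscopic lifts and their periods in \S\ref{S:per} and their congruences in \S\ref{S:cong}. The two divisibilities and Theorem A are proved in \S\ref{S:main}.

\section{Notation and definitions}\label{S:not}

\subsection{Galois representations}
The hypotheses of Theorem A are in force throughout. The theorem is insensitive to finite extensions of $\cK$, which we make when needed. Let $\ur$ be the ring of integers of the maximal unramified extension of $\cK$. A cuspidal representation of $\GL_m(\A_E)$ which is conjugate self-dual and regular algebraic up to twist is tempered, and its Galois representation satisfies local-global compatibility at all finite places \cite{Ca}. Thus $V$ and $\ad\rho_i$ are pure of weight $0$ everywhere. For them $H^1_f=H^1$ locally away from $p$, and $H^1_f=H^1_g$ above $p$. By (1) and (2), $\rho_i$ is irreducible over $E(\mu_{p^\infty})$, so \cite[Theorem A]{Th} gives
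\begin{equation}\label{adj}
H^1_f(F,\ad\rho_i\ot\cK)=0 .
\end{equation}
Here $H^1(F,\ad\rho_i)$ classifies the conjugate self-dual first order deformations.

\subsection{Auxiliary primes and limits}\label{SS:primes}
We take $S$ to contain the primes above $p$ and those at which $E/\Q$, $\Pi_1$ or $\Pi_2$ ramifies, and to be so large that $\cO_{E,S}$ is principal. Then the characters of $G_E$ which are trivial above $S$ and have conductor dividing $q$ are the characters of $(\cO_E/q)^\times/\cO_{E,S}^\times$. So $E_q$ exists whenever $\q$ splits in $E(\mu_{p^N},(\cO_{E,S}^\times)^{1/p^N})$. It is cut out by $x\mapsto x/\bar x\bmod\q$, taken modulo $p^N$-th powers.

We call $q=\q\bar\q\notin S$ \emph{admissible of level $N$ and type $j$} if $E_q$ exists and $\bar\rho_1({\rm Frob}_\q)$, $\bar\rho_2({\rm Frob}_\q)$ are regular semisimple with exactly $j$ common eigenvalues. Then $\Nq\equiv1\bmod p^N$. The primes of type $0$ form $\cP_N$. From now on, $Q$ is a finite set of admissible primes of level $N$, all of type $0$ except possibly for one of type $1$. Define $\Gamma_Q$ and $\theta_Q$ as in \eqref{theta}. Put $\Lambda_Q=\cO[\Gamma_Q]$, and let $\Psi:G_E\to\Lambda_Q^\times$ be the tautological character. We view elements of group rings as functions of characters. The letter $\kappa$ denotes positive integers which may depend on $\sharp Q$, but not otherwise on $Q$ or $N$.

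Fix a non-principal ultrafilter $\mathcal U$ on the set of levels $N$. A \emph{system} is a sequence of ordered sets $Q$ as above, one for $\mathcal U$-almost every $N$, whose size $r$ and types do not depend on $N$. The ring $\bO=\varprojlim_m\prod_{\mathcal U}\ur/\lam^m$ is a complete discrete valuation ring with uniformizer $\lam$. Since $(1+Y)^{p^N}-1\to0$, every sequence of elements of $p^{-\kappa}\ur[\Gamma_Q]$ has a coefficientwise limit in $\bO[[Y_1,\dots,Y_r]][1/p]$. The same holds for powers of $\Gamma_Q$, and limits respect the ring operations. For a system we use the same symbol for a sequence and its limit.

\subsection{Howe vectors}\label{SS:howe}
Consider a local field of residue characteristic different from $p$, with integers $\mathfrak o$, uniformizer $\varpi$ and an unramified additive character $e$. Let $N_m\subset\GL_m$ be the upper unipotent group. For $l\geq1$ put
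\[J_m=\delta\,(1+\varpi^l{\rm M}_m(\mathfrak o))\,\delta^{-1},\qquad\delta={\rm diag}(1,\varpi^{2l},\dots,\varpi^{2l(m-1)}).\]
Let $\epsilon_m$ be the idempotent of the character $g\mapsto e(\sum g_{i,i+1})$ of $J_m$. The pro-order of $J_m$ is prime to $p$, so $\epsilon_m$ is defined over $\ur$. We recall the following facts from \cite{Ro}, \cite{Ba}. For an irreducible generic representation and large $l$, the image of $\epsilon_m$ is a line. It is spanned by a Whittaker function $W_J$ with $W_J(1)=1$, whose restriction to $\GL_{m-1}$ is supported on $N_{m-1}J_{m-1}$. If $W^\circ$ is spherical and $W^\circ(1)=1$, then $\epsilon_mW^\circ=W_J$.

On the second factor of $\GL_m\times\GL_{m-1}$ we use $e^{-1}$ in place of $e$. The Rankin--Selberg integral of two Howe vectors, twisted by any tame character, is then
\begin{equation}\label{howe}
Z(s,W_J,W'_J)=\vol(N_{m-1}\backslash N_{m-1}J_{m-1})=\int_{N_{m-1}\backslash\GL_{m-1}}|W_J|^2 .
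\end{equation}

\subsection{Mazur--Tate elements}
\begin{lm}\label{L:MT}
There is $\Omega\in\C^\times$, independent of $p$, $N$ and $Q$, such that $L(1)/\Omega$ is algebraic and $L(1)\theta_Q/\Omega\in\ur[\Gamma_Q]$.
\end{lm}
\begin{proof}
Twist the one of $\Pi_1,\Pi_2^\vee$ of even rank by $|\det|^{1/2}$. Both become cohomological, and the point $s=1$ becomes $1/2$. By \eqref{I}, the two coefficient systems have a nonzero $\GL_{a-1}$-invariant pairing. Take factorizable Whittaker vectors, and integrate the cup product of the associated cuspidal classes of lowest degree over the components $X_x$ of the arithmetic manifold of $\GL_{a-1}$ of level $K'$. By the main identity of \cite[\S2]{Ra},
\[\sum_x\psi(x)\int_{X_x}=c_\infty\vol(K')^{-1}\prod_{w\nmid\infty}Z_w(1,\psi),\]
where the product is defined by analytic continuation. The constant $c_\infty$ is nonzero by \cite{Su}.

At the places ramified in $E/\Q$, $\Pi_1$ or $\Pi_2$, the character $\psi$ is trivial. There we fix vectors with $Z_w\neq0$ such that, with spherical vectors elsewhere, both classes are integral over a number field. Now apply $\epsilon_a$ and $\epsilon_{a-1}$ at the places above $Q$. The classes remain integral over $\ur$, so the integrals have denominators bounded independently of $p$ and $Q$. By \eqref{howe}, each place above $Q$ contributes a power of its residue characteristic to the right side. So the right side is $L^Q(1,\psi)$ times a fixed constant and a unit independent of $\psi$.
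\end{proof}

Thus a system $Q$ has a limit $\theta_Q\in\bO[[Y]][1/p]$.

\subsection{Selmer complexes}
For $v$ above $S$ let $U_v=[T\to Z^1_f(G_v,T)]$, where $Z^1_f$ consists of the cocycles whose class in $H^1(E_v,V)$ lies in $H^1_f$. Since $\Psi$ is trivial on $G_v$, we can form the Selmer complex \cite{Ne}
\[C_Q={\rm Cone}\Big(C(G_{E,S\cup Q},T\ot\Lambda_Q)\oplus\bigoplus_{v|S}U_v\ot\Lambda_Q\to\bigoplus_{v|S}C(G_v,T\ot\Lambda_Q)\Big)[-1].\]
For a $\Lambda_Q$-module $M$, the group $H^1(C_Q\ot M)$ consists of the classes in $H^1(G_{E,S\cup Q},T\ot M)$ which come from $H^1_f(E_v,T)\ot M$ at each $v|S$. In particular $\Sel=H^1(C_\emptyset\ot\cK/\cO)$. Put
\[\cS=H^1(C_\emptyset\ot k),\qquad s=\dim\cS .\]
By Poitou--Tate duality, $H^2(C_\emptyset\ot k)$ is dual to the dual Selmer group $\cS^*\subset H^1(G_{E,S},\bar V^\vee(1))$. Also $C_Q\ot k$ has no cohomology outside degrees $1$ and $2$, because $\bar V$ is irreducible of dimension $>1$. Its Euler characteristic is zero, because $V^c\simeq V^\vee$ and $0$ is not a Hodge--Tate weight of $V$. Hence $C_Q$ is represented by a square matrix $A_Q$ over $\Lambda_Q$, placed in degrees $1$ and $2$. Put
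\[D_Q=\det A_Q .\]

For $Q=Q'\sqcup\{q\}$, inflation gives an exact triangle
\begin{equation}\label{tri}
C_{Q'}\to C_Q\ot\Lambda_{Q'}\to\bigoplus_{w|q}\big[T(-1)\ot\Lambda_{Q'}\xrightarrow{\ {\rm Frob}_w-1\ }T(-1)\ot\Lambda_{Q'}\big],
\end{equation}
with the last term in degrees $1$ and $2$. If $q$ has type $0$, this term is acyclic and the Euler factors at $q$ are units. So
\begin{equation}\label{res}
D_Q|_{Y_q=0}=\text{unit}\cdot D_{Q'},\qquad\theta_Q|_{Y_q=0}=\text{unit}\cdot\theta_{Q'}\qquad(q\text{ of type }0).
\end{equation}
If all primes of $Q$ have type $0$, we take $A_Q$ of size $s$. Then $\Sel$ is the kernel of $A_Q(0)$ on $(\cK/\cO)^s$, and $\theta_Q(0)$ is a unit.

\section{Endoscopic lifts and their periods}\label{S:per}

\subsection{Unitary groups}\label{SS:lift}
Let $H\subset G$ be the unitary groups of the standard definite hermitian spaces $E^{n-1}\subset E^n$. We use the endoscopic classification for them (\cite{KMSW}, \cite{CZ}). For a generic parameter, a member of the global packet has multiplicity one if the product of its local characters is trivial on the global component group, and multiplicity zero otherwise. A representation with non-generic parameter is non-generic at split places.

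The component group of $\Pi=\Pi_1\boxplus\Pi_2$ is $(\mathbf Z/2)^2$. The product condition is automatic on the diagonal element, so it suffices to test the generator belonging to the summand of even rank. At a finite place we take the generic member of the packet. As $n$ is odd, its character is $1$ or $(-1)^{\dim}$, which is trivial on this generator. At an infinite place the character of the compact form alternates in sign along the ordered weights. By \eqref{I}, the summand of even rank occupies an even number of positions of equal parity. So the condition holds, and we obtain a tempered automorphic representation $\pi$ of $G(\A_F)$ with base change $\Pi$.

Fix a split prime $q_0=\q_0\bar\q_0\nmid p$ at which $\Pi$ is unramified. The next lemma is the argument of Burger--Sarnak as used in \cite{Pr}.

\begin{lm}\label{L:aux}
There is an automorphic representation $\sigma$ of $H(\A_F)$, with cuspidal base change $\Sigma$, such that the $H$-period is nonzero on $\pi\ot\sigma$. Moreover, wild inertia at $\q_0$ acts on the Galois representation $\rho_\sigma$ of $\Sigma|\det|^{1/2}$ through a scalar character of order $>n^2$.
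\end{lm}
\begin{proof}
Twist a depth zero supercuspidal representation of $H(F_{q_0})$ by a character of order $>n^2$ on the principal units. Let $\mathbf e$ be the Bernstein projector of the resulting inertial class. The restriction of the generic representation $\pi_{q_0}$ to $\GL_{n-1}$ contains the compactly supported Whittaker functions. So there is $\varphi=\mathbf e\varphi\neq0$ in $\pi$. By weak approximation, $\varphi(g)\neq0$ for some $g$ with trivial component at $q_0$. Take for $\sigma^\vee$ a constituent of the representation generated by $h\mapsto\varphi(hg)$.
\end{proof}

We enlarge $S$ so that it contains $q_0$ and the primes where $\pi$ or $\sigma$ ramifies. Fix a neat level $K\subset(G\times H)(\A_{F,f})$ which is hyperspecial outside $S$ and small enough at $S$. For a character $\psi=(\psi_1,\psi_2)$ of $\Gamma_Q^2$ put
\[\Pi_\psi=\Pi_1\psi_1\boxplus\Pi_2\psi_2,\qquad\cL_i(\psi_i)=L^Q(\tfrac12,\Pi_i\psi_i\times\Sigma).\]
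The $\psi_i$ are trivial at $S$ and at all non-split places. So the local packets at these places, and the multiplicities, do not depend on $\psi$. In particular there is an automorphic $\pi_\psi$ with base change $\Pi_\psi$ which agrees with $\pi$ there. Put $\Lambda=\cO[\Gamma_Q^2]$, with tautological characters $\Psi_1,\Psi_2$. We map $\Lambda_Q$ to $\Lambda$ by $\Psi\mapsto\Psi_1/\Psi_2$.

\subsection{The test functions}
At the places of $S\cup Q\cup\infty$ we use the measures given by the standard invariant forms. Elsewhere we give hyperspecial subgroups volume one. At $q\in Q$, congruence subgroups then have volume a power of $\Nq$. For a test function $f$ on $G\times H$ put
\[I(f)=\int_{[H]}\int_{[H]}\sum_{\gamma\in(G\times H)(F)}f(h_1^{-1}\gamma h_2)\,dh_1\,dh_2=\sum_{\pi',\sigma'}I_{\pi'\ot\sigma'}(f).\]
The Ichino--Ikeda formula holds for all everywhere tempered representations, including endoscopic ones \cite{BCZ}. For $f$ equal to the unit outside $S\cup Q\cup\infty$, it reads
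\begin{equation}\label{II}
I_{\pi_\psi\ot\sigma}(f)=c_0\,\frac{L^{S\cup Q}(\frac12,\Pi_\psi\times\Sigma)}{L^{S\cup Q}(1,\pi_\psi,{\rm Ad})\,L^{S\cup Q}(1,\sigma,{\rm Ad})}\prod_{v\in S\cup Q\cup\infty}I_v(f_v).
\end{equation}
Here $c_0\neq0$ does not depend on $Q$ or $\psi$, since with our measures the abelian $L$-factors in the formula cancel those in the Tamagawa measures. The local factor is $I_v(f_v)=\sum_u\alpha_v(f_vu,u)$, summed over an orthonormal basis, where $\alpha_v(u,u')=\int_{H(F_v)}(hu,u')\,dh$. By Lemma \ref{L:aux}, $L(\frac12,\Pi\times\Sigma)\neq0$ and all $\alpha_v$ are nonzero on $\pi_v\ot\sigma_v$.

For $v\in S\cup\infty$, fix $f_v$ with $I_v(f_v)\neq0$ which kills the other members of the local packet. At infinity we take a matrix coefficient. For $q\in Q$, with $l$ large, put
\[f_q=\epsilon_n\ot(\epsilon_{n-1}*\mathbb I_{\GL_{n-1}(\mathfrak o)}*\epsilon_{n-1}).\]

\begin{lm}\label{L:loc}
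$I_q(f_q)$ is $L(1,\sigma_q,{\rm Ad})^{-1}$ times a power of $\Nq$ independent of $\psi$.
\end{lm}
\begin{proof}
Use Whittaker models, with the inner products $\int_{N_{m-1}\backslash\GL_{m-1}}$. The spherical function on $\GL_m$ has square norm $\vol(\GL_m(\mathfrak o))L(1,{\rm Ad})$. We have $\alpha_q(u,u)=|Z(\frac12,u)|^2$ by \cite[\S18.4]{SV} (see also \cite[\S4]{Zh}). The unramified computation confirms that the constant is $1$ for our measures. The first factor of $f_q$ is the orthogonal projection to $W_J$. The second is $W\mapsto L(1,\sigma_q,{\rm Ad})^{-1}(W,W'_J)W'_J$. Now apply \eqref{howe}.
\end{proof}

\subsection{Integrality of periods}
Let $Q\neq\emptyset$. Call an automorphic representation $\pi'$ of $G$ \emph{relevant} if $\pi'_\infty\simeq\pi_\infty$, it has a vector of level $K$ outside $Q$, and $\epsilon_n\pi'_q\neq0$ for $q\in Q$. There are finitely many of these, and their parameters are generic. So they have Galois representations $\rho_{\pi'}$. Let $\mathcal H$ be the spherical Hecke algebra of $G$ over $\cO$ at the split primes outside $S\cup Q$. Let $\Delta_Q$ be the $p$-part of $\prod_{q\in Q}(\cO_F/q)^\times$.

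\begin{prop}\label{P:int}
Let $N$ be large and $h\in\Lambda\ot\mathcal H$. Suppose that for each $\psi$ the operator $h_\psi$ kills every relevant $\pi'$ whose base change is not $\Pi_\psi$. Then the function
\[\psi\mapsto\frac{h_\psi(\pi_\psi)}{(\sharp\Delta_Q)^n}\cdot\frac{\cL_1(\psi_1)\cL_2(\psi_2)}{\theta_Q(\psi_1/\psi_2)}\]
belongs to $p^{-\kappa}\ur[\Gamma_Q^2]$.
\end{prop}
\begin{proof}
Only representations $\sigma'$ of the fixed weight and level contribute to $I(f)$. Fix a spherical Hecke operator $h'$ which isolates the packet of $\sigma$ among them. For large $N$ its primes lie outside $Q$. Use $h\ot h'$ as the test function outside $S\cup Q\cup\infty$.

Then $I(f)\in p^{-\kappa}\ur[\Gamma_Q^2]$. Indeed, $I(f)$ is a finite sum of values of $f$, averaged over $H(F_\infty)^2$, multiplied by volumes. The volumes have bounded denominators, as the level is fixed at $S$ and has pro-order prime to $p$ at $Q$. The elements $\gamma$ which occur lie in a fixed compact set at $p$. The averaged $f_\infty$ is a fixed polynomial in $\gamma$, so its values are $p$-adically bounded.

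The value of $I(f)$ at $\psi$ is $h_\psi(\pi_\psi)h'(\sigma)$ times \eqref{II}. We have
\[L(s,\pi_\psi,{\rm Ad})=L(s,\Pi_1,{\rm As}^-)\,L(s,\Pi_2,{\rm As}^-)\,L(s,\psi_1/\psi_2).\]
The factors at $S$ are constant, and Lemma \ref{L:loc} restores the Euler factors of $L(1,\sigma,{\rm Ad})$ at $Q$. Since each $\bar\rho_i({\rm Frob}_\q)$ is regular semisimple, the two Asai factors at $q$ have product $(1-\Nq^{-1})^{-n}$ times a unit. This gives the proposition.
\end{proof}

\section{Endoscopic congruences}\label{S:cong}

\subsection{The Hecke algebra}
For each $q\in Q$ choose a Frobenius lift $\phi_q\in G_\q$. Let $\bar\alpha_{q,1},\dots,\bar\alpha_{q,n}$ be the eigenvalues of $\bar\rho_1(\phi_q)$ followed by those of $\bar\rho_2(\phi_q)$. Put $i(j)=1$ for $j\leq a$ and $i(j)=2$ for $j>a$. Define elements of $\Lambda_Q$ by
\[R=\prod_{q\in Q}\det(1-\phi_q\mid T\ot\Psi),\qquad R'=\prod_{q\in Q}\prod_\pm\det(1-\Nq^{\pm1}\phi_q\mid T\ot\Psi).\]

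Let $\pi'$ be relevant, with $\bar\rho_{\pi'}\simeq\bar\rho_1\oplus\bar\rho_2$. Inertia at $\q$ acts tamely, with eigenvalues of $p$-power order. Frobenius permutes these in orbits of $p$-power length, and so fixes them because $p>n$. Hence the semisimplification of $\rho_{\pi'}|_{G_\q}$ is a sum of characters, whose restrictions to inertia factor through $\Delta_Q$.

Let $\cZ$ be the set of triples $(\pi',\psi,(\chi_{q,j}))$ of the following kind. The representation $\pi'$ is as above and has no monodromy at $Q$, $\psi$ is a character of $\Gamma_Q^2$, and $\chi_{q,1},\dots,\chi_{q,n}$ is an ordering of the characters at $\q$ with
\[\chi_{q,j}(\phi_q)\equiv\bar\alpha_{q,j},\qquad\chi_{q,j}=\psi_{i(j)}\text{ on inertia}.\]
Let $\T\subset\prod_\cZ\overline\Q_p$ be the $\Lambda$-algebra generated by the traces of $\rho_{\pi'}$ and the $\chi_{q,j}(\phi_q)$. It is local, reduced and finite over $\cO$. The triples given by $\pi_\psi$ with the evident ordering define a $\Lambda$-algebra map $\ev:\T\to\Lambda$. Put $\wp=\ker\ev$.

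\begin{prop}\label{P:den}
Let $N$ be large and $t\in R\cdot\Ann(\wp)$. Then
\[R'\ev(t)\,\cL_1\cL_2/\theta_Q\in p^{-\kappa}\ur[\Gamma_Q^2].\]
\end{prop}
\begin{proof}
Write $t$ as a polynomial over $\Lambda$ in traces and the $\chi_{q,j}(\phi_q)$. Multiply it by
\[\prod_{q}\prod_{j\neq j'}\big(\chi_{q,j}(\phi_q)-\Nq\,\chi_{q,j'}(\phi_q)\big)\cdot\sum_{(g_{q,j})\in\Delta_Q^n}\ \prod_{q,j}(\chi_{q,j}\Psi_{i(j)}^{-1})(g_{q,j}).\]
The first factor vanishes if there is monodromy. The second is $(\sharp\Delta_Q)^n$ times the indicator function of the condition on inertia. Multiply also by the indicator functions of the congruence conditions on $\rho_{\pi'}$ and on $\chi_{q,j}(\phi_q)$. On the finite set of relevant $\pi'$ these are polynomials over $\cO$. Finally sum over all orderings of the characters.

A sum $\sum_{w\in S_n}\prod_j\chi_{q,w(j)}(g_j)$ is an integral polynomial in traces. By Chebotarev's theorem, the result is therefore the action of some $h\in\Lambda\ot\mathcal H$. Now $t$ vanishes at every point of $\cZ$ not factoring through $\ev$, and wherever $R$ vanishes. So $h$ satisfies the hypothesis of Proposition \ref{P:int}, and at $\pi_\psi$ only the evident ordering contributes. Thus $h_\psi(\pi_\psi)$ is the value at $\psi$ of $(\sharp\Delta_Q)^nR'\ev(t)$ times a unit of $\Lambda$.
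\end{proof}

\subsection{Congruences and Selmer groups}
Let $v|p$. The weight and the level at $p$ are fixed. So all $\rho_{\pi'}|_{G_v}$ become semistable over one finite extension, and have Hodge--Tate weights in one interval. Call a finite $\cO[G_v]$-module \emph{semistable} if it is a subquotient of a lattice in a representation with these two properties. By \cite{Li}, a lattice all of whose finite quotients are semistable has these properties itself. The following is the kind of comparison made in \cite{NT1}.

\begin{lm}\label{L:st}
Let $U=\Hom(\rho_j,\rho_i)$ with $i,j\in\{1,2\}$. There is $\kappa$, independent of $m$, such that if $x\in H^1(E_v,U/\lam^m)$ defines a semistable extension, then $\lam^\kappa x$ comes from $H^1_f(E_v,U)$.
\end{lm}
\begin{proof}
The classes of semistable extensions form a submodule containing the image of $H^1_f$. After multiplication by a fixed power of $\lam$, the class $x$ lifts to $H^1(E_v,U)$. So if the lemma fails, there are classes $y$, primitive in the free module $H^1/H^1_f$, such that $\lam^by$ is semistable modulo $\lam^m$ with $m-b$ arbitrarily large. The extension $y\bmod\lam^{m-b}$ is a subquotient of this one, so it is semistable. A limit of such classes $y$ is primitive and lies in $H^1_g=H^1_f$. This is absurd.
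\end{proof}

\begin{prop}\label{P:cong}
There is $t\in R\cdot\Ann(\wp)$ with $\ev(t)=(pR)^\kappa D_Q$.
\end{prop}
\begin{proof}
Let $\mathcal A$ be the image of $\T[G_E]$ in $\prod_\cZ{\rm M}_n(\overline\Q_p)$. Every finite $G_v$-subquotient of $\mathcal A$ is semistable for $v|p$. By \cite[Theorem 1.4.4]{BC}, $\mathcal A$ is a generalized matrix algebra with diagonal blocks ${\rm M}_a(\T)$, ${\rm M}_{a-1}(\T)$ and off-diagonal modules $B,B'$. The reducibility ideal $\mathfrak I=BB'$ lies in $\wp$. Since $\Fitt(B)$ kills $\mathfrak I$,
\[\Fitt_\T(B)\Fitt_\T(\wp/\mathfrak I)\subset\Ann(\wp).\]
Fitting ideals commute with base change. So it suffices to show that
\[p^\kappa D_Q\in\Fitt_\Lambda(M),\quad(pR)^\kappa\in\Fitt_\Lambda(M'),\qquad M=B/\wp B,\quad M'=\wp/(\mathfrak I+\wp^2).\]

The upper right block of $\mathcal A$ gives an injection of the Pontryagin dual $M^\vee=\Hom_\Lambda(M,\Lambda^\vee)$ into $H^1(G_{E,S\cup Q},T\ot\Lambda^\vee)$. Indeed, injectivity can be checked on the socle, where it is \cite[Theorem 1.5.5]{BC}. In particular $M$ has at most $\kappa$ generators. At $v|S$ the module $\Lambda^\vee$ is a sum of copies of $\cK/\cO$ with trivial action. If $v\nmid p$ then $H^1(E_v,V/T)$ is finite, and if $v|p$ then Lemma \ref{L:st} applies. Therefore
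\[p^\kappa M^\vee\subset H^1(C_Q\ot\Lambda^\vee)=({\rm coker}_\Lambda\,{}^{\rm t}A_Q)^\vee .\]
Thus $D_Q\in\Fitt(p^\kappa M)$, and the first claim follows.

The diagonal blocks give representations $\rho_i'$ over $\T/(\mathfrak I+\wp^2)=\Lambda\oplus M'$ which deform $\rho_i\Psi_i$. They are conjugate self-dual, by the uniqueness of the decomposition of the trace \cite[Proposition 1.5.1]{BC}. So $\rho'_i\Psi_i^{-1}$ defines a class $x_i\in H^1(F,\ad\rho_i\ot M')$.

Let $q\in Q$. The image of $G_\q$ in $\mathcal A$ is abelian, and $\bar\rho_i(\phi_q)$ is regular. So $\rho'_i|_{G_\q}$ is a sum of characters $\chi'_{q,j}$ with $i(j)=i$. For $g$ in inertia or equal to $\phi_q$, the identity
\[(g-\chi_{q,j}(g))\prod_{j'\neq j}(\phi_q-\chi_{q,j'}(\phi_q))=0\]
holds at each point of $\cZ$, hence in $\mathcal A$. Apply it to the line of $\chi'_{q,j}$. As $\chi'_{q,j}(g)-\chi_{q,j}(g)\in M'$, we get
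\[R\cdot(\chi'_{q,j}(g)-\chi_{q,j}(g))=0 .\]
Thus $Rx_i$ is unramified at $Q$. Composing with linear maps $M'\to\cK/\cO$ and using Lemma \ref{L:st} and \eqref{adj}, we find $p^\kappa Rx_i=0$. So $p^\kappa R$ kills the components in $M'$ of all traces and of the $\chi'_{q,j}(\phi_q)$. Hence $p^\kappa R^2$ kills the components of all generators of $\T$, and these generate $M'$. Finally $\Hom_\Lambda(M',k)$ injects into $k^{n\sharp Q}\oplus\bigoplus_iH^1(G_{E,S\cup Q},\ad\bar\rho_i)$. So $M'$ has at most $\kappa$ generators, and the second claim follows.
\end{proof}

We do not yet know that $D_Q(0)\neq0$, so we need a second annihilator.

\begin{lm}\label{L:t0}
If all primes of $Q$ have type $0$ and $N$ is large, there is $t_0\in\Ann(\wp)$ such that $\ev(t_0)(\mathbf 1)$ is nonzero and independent of $N$ and $Q$.
\end{lm}
\begin{proof}
Consider the $\cO$-valued forms on $G$ of weight $\pi_\infty$ and level $K$ outside $Q$, whose level at $Q$ is the kernel of the map from the Iwahori subgroup to $\Delta_Q^n$. Localize at $\bar\rho_1\oplus\bar\rho_2$, and at the ordered eigenvalues $\bar\alpha_{q,j}$ for the Iwahori operators. Since $K$ is neat, this module is free over $\cO[\Delta_Q^n]$, as usual in the Taylor--Wiles method. The $\bar\alpha_{q,j}$ are distinct and $\Nq\equiv1$, so the components at $q$ which occur are irreducible principal series.

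By base change we get a free $\Lambda$-module whose fibre at $\psi$ is the sum of the spaces of $K$-fixed vectors outside $Q$ of the $\pi'$ in the triples of $\cZ$ above $\psi$. The packet of $\Pi_\psi$ contributes a dimension $d$ independent of $\psi$. The fibre at $\mathbf 1$ is the localized space of level $K$.

Fix a spherical Hecke operator $h$ separating $\Pi$ from the other eigensystems of level $K$. As $\Lambda$ is reduced, its characteristic polynomial is $(X-\ev(h))^dP(X)$ with $P\in\Lambda[X]$. Put $t_0=P(h)$. If $t_0$ is nonzero at a triple, the eigenvalue of $h$ there is $\ev(h)(\psi)$ and has multiplicity exactly $d$. So the triple comes from the packet of $\Pi_\psi$. Hence $t_0\wp=0$. The value of $\ev(t_0)$ at $\mathbf 1$ is as required by the choice of $h$.
\end{proof}

\section{The structure of Selmer groups}\label{S:main}

\subsection{The choice of primes}
\begin{defn}
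A system $Q$ is \emph{good} if it contains a nonempty system $Q_1$ of primes of type $0$ such that:
\begin{enumerate}
\item[(a)] the linear parts modulo $\lam$ of the $s^2$ entries of $A_{Q_1}$ are linearly independent;
\item[(b)] for $q\in Q_1$, the limit of $L_q(\frac12,\Pi\times\Sigma)^{-1}$ is nonzero;
\item[(c)] for $q\in Q\smallsetminus Q_1$, the image of ${\rm Frob}_\q$ in $\Gamma_{Q_1}/p$ is nontrivial.
\end{enumerate}
\end{defn}

\begin{lm}\label{L:cheb}
{\rm(i)} Every system $Q_0$ of type $0$ extends to a good system $Q_0\sqcup Q_1$ with $\sharp Q_1>s^2$.

{\rm(ii)} Let $s\geq1$ and let $Q_1$ be as in {\rm(i)}. There is a system $q$ of type $1$, with prescribed Frobenius in $\Gamma_{Q_1}/p$, such that the localizations of $\cS$ and $\cS^*$ are nonzero at $\q$ and zero at $\bar\q$.
\end{lm}
\begin{proof}
Put $E_\infty=E(\mu_{p^\infty},(\cO_{E,S}^\times)^{1/p^\infty})$. This is a pro-$p$ extension of $E(\mu_p)$. Replace $\gamma_0,\gamma_1$ and the scalar element of (2) by their prime-to-$p$ parts, so that they fix $E_\infty$. Let $\mathcal N$ be the absolute Galois group of $E(\bar V)E_\infty$. The scalar element is central in $G_E/\mathcal N$, so restriction to $\mathcal N$ is injective on $\cS$ and $\cS^*$. Evaluation at $g$ and at its complex conjugate $g^c$ gives a homomorphism
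\[\mathcal N\to\big(\Hom(\cS,\bar V)\times\Hom(\cS^*,\bar V^\vee(1))\big)^2 .\]
The four factors are isotypic for $\bar V,\bar V^\vee(1),\bar V^\vee,\bar V(1)$. By (2), the image is a product of four subgroups, and each spans its factor over $k$.

(i) Let $q$ have type $0$, and let $\chi\in\Hom(G_E,\F_p)$ cut out the first layer of $E_q$. Up to a nonzero scalar, the coefficient of $Y_q$ in $A_{Q_1}$ modulo $\lam$ is the pairing $\beta_q(x,y)=\langle\chi\cup x,y\rangle$ on $\cS\times\cS^*$. Let $\xi,\eta$ be cocycles for $x,y$. The class of $\xi\cup\eta$ is locally trivial and $\cO_{E,S}$ is principal. So $\xi\cup\eta=dz$ for a cochain $z$ on $G_{E,S}$. At $w|q$ write $\eta=dm_w$. Then $-\chi\cup z$ is a primitive of $\chi\cup\xi\cup\eta$, and $\chi$ vanishes above $S$. Hence
\[\beta_q(x,y)=\pm\sum_{w|q}{\rm inv}_w\big(\chi\cup(z+\xi\cup m_w)\big).\]
The cocycle $z+\xi\cup m_w$ is unramified. With $\chi$ normalized on inertia at $\q$, the invariant is its value at Frobenius, up to a fixed sign.

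Take $g,h\in\mathcal N$ with only the first, respectively only the second, of the four components nonzero. Changing ${\rm Frob}_\q$ from $\gamma_0$ to $\gamma_0[g,h]$ leaves the term at $\bar\q$ unchanged. It changes the term at $\q$ by $z([g,h])=\pm\langle\xi(g),\eta(h)\rangle$. These differences span all bilinear forms on $\cS\times\cS^*$. By Chebotarev's theorem and \S\ref{SS:primes}, we obtain (a) by taking, for each $N$, primes whose Frobenius elements approximate $\gamma_0$ and finitely many elements $\gamma_0[g,h]$.

We may multiply each of these elements by wild inertia at $\q_0$. This affects none of the above, and it scales $(\rho_1\oplus\rho_2)\ot\rho_\sigma$ by any of more than $n^2$ scalars. So we can avoid the eigenvalue $1$ at $\q$. In the limit the eigenvalues at $\bar\q$ are the inverses, and (b) follows.

For $q'\in Q_0$ write $\q'\cO_{E,S}=(\varpi')$. Condition (c) for $q'$ holds if $\varpi'/\bar\varpi'$ is not a $p$-th power modulo some $\q$ with $q\in Q_1$. We arrange this by multiplying the prescribed Frobenius by inertia at $\q'$, which again affects nothing else.

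(ii) Choose $g\in\mathcal N$ whose last two components vanish, and whose first two are nonzero in the coinvariants of $\gamma_1$. Cocycles are coboundaries on the closed group generated by $\gamma_1$, which has order prime to $p$. So Frobenius elements approximating $\gamma_1g$ give the stated localizations. Multiplication by inertia at $Q_1$ adjusts the image in $\Gamma_{Q_1}$.
\end{proof}

\subsection{One divisibility}
\begin{prop}\label{P:div}
If $Q$ is a good system, then $\theta_Q$ divides $D_Q$ in $\bO[[Y]][1/p]$.
\end{prop}
\begin{proof}
Put $Z=R^\kappa R'D_Q$. By Propositions \ref{P:den} and \ref{P:cong}, at each level there is $\Phi\in p^{-\kappa}\ur[\Gamma_Q^2]$ with
\begin{equation}\label{key}
\Phi(\psi_1,\psi_2)\,\theta_Q(\psi_1/\psi_2)=Z(\psi_1/\psi_2)\,\cL_1(\psi_1)\cL_2(\psi_2).
\end{equation}

We first show that $\Phi\theta_Q$ has nonzero limit. For $Q_1$ the elements $R,R'$ are units. So Lemma \ref{L:t0} gives a relation like \eqref{key} for $Q_1$, with an element $\Phi_0$ and with $\ev(t_0)$ in place of $Z$. The limit of $\Phi_0$ has nonzero constant term, by (b) and $L(\frac12,\Pi\times\Sigma)\neq0$. On characters of $\Gamma_{Q_1}^2$ we have
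\[\Phi\,\theta_Q\ev(t_0)=Z\,\mathcal E\,\Phi_0\,\theta_{Q_1},\qquad\mathcal E(\psi)=\prod_{q\in Q\smallsetminus Q_1}L_q(\tfrac12,\Pi_\psi\times\Sigma)^{-1}.\]
By (c), the limits of $\mathcal E$ and of the restrictions of $R$ and $R'$ are nonzero. So is that of the restriction of $D_Q$, by (a), (c) and \eqref{tri}. This proves the claim.

Let $\mathcal G=\Phi\theta_Q/Z$, formed from the limits. It is a nonzero element of the fraction field of $\bO[[x,y]]$, where $x,y$ are the two sets of variables. The product form of \eqref{key} gives an identity at each level which, in the limit, says
\[\mathcal G(x,y)\,\mathcal G(x',y')=\mathcal G(x,y')\,\mathcal G(x',y).\]
Let $\mathfrak P\neq(\lam)$ be a height one prime of $\bO[[Y]]$. Pull it back to $\bO[[x,y,x',y']]$ by $1+Y=(1+x)/(1+y)$. The resulting prime meets each of $\bO[[x',y']]$, $\bO[[x,y']]$ and $\bO[[x',y]]$ in $0$. So $\mathcal G(x,y)$ has order zero there. As $\Phi$ has no pole there, $\ord_{\mathfrak P}\theta_Q\leq\ord_{\mathfrak P}Z$.

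In the limit $R'=R^2$, so $\theta_Q$ divides $R^{\kappa+2}D_Q$. If there is no prime of type $1$, then $R$ is a unit. If $q$ has type $1$, then $R$ is a unit times $1-u\Psi(\phi_q)$ with $u\in\bO^\times$. Repeat the argument with $\phi_q$ multiplied by inertia, so that this factor becomes $1-u\Psi(\phi_q)(1+Y_q)$. The two factors are coprime, because a common divisor divides $Y_q$, and $Y_q\nmid R$ by (c). The proposition follows.
\end{proof}

\subsection{The opposite divisibility}
\begin{thm}\label{T:main}
The group $\Sel$ is finite. For every system $Q$ of primes of type $0$,
\[\theta_Q\in\frac{D_Q}{D_Q(0)}\cdot\bO[[Y]]^\times .\]
\end{thm}
\begin{proof}
Choose $Q_1$ for $Q_0=Q$ by Lemma \ref{L:cheb}(i). For a good system $Q'$, let $\theta^\circ_{Q'}\in\bO[[Y]]$ be $\theta_{Q'}$ scaled to be nonzero modulo $\lam$. By Proposition \ref{P:div}, $D_{Q'}=\theta^\circ_{Q'}\delta_{Q'}$ with $\delta_{Q'}\in\bO[[Y]]$. We claim that $\delta_{Q_1}$ is a unit.

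Suppose not. Then $s\geq1$. By (a), the initial form of $D_{Q_1}$ modulo $\lam$ is $\det X$, where $X$ is an $s\times s$ matrix of independent linear forms. This polynomial is irreducible, so $\theta^\circ_{Q_1}$ is a unit.

Choose $q$ as in Lemma \ref{L:cheb}(ii), such that the linear part $\tau$ modulo $\lam$ of $\Psi({\rm Frob}_\q)$, in the variables of $Q_1$, is independent of the entries of $X$. The system $Q_2=Q_1\sqcup\{q\}$ is good. From now on we work modulo $\lam$ and write $Y=Y_q$. The last term of \eqref{tri} is represented by ${\rm diag}(P,P')$, where $P$ and $P'$ have nonzero multiples of $\tau$ as initial forms. So $C_{Q_2}$ is represented by a matrix of size $s+2$ of the form
\[\begin{pmatrix}A_{Q_1}+Y*&b&b'\\ Yc&P+Y*&Y*\\ Yc'&Y*&P'+Y*\end{pmatrix}.\]
At the origin, the columns $b,b'$ are dual to the localizations of $\cS^*$ at $\q,\bar\q$. The rows $c,c'$ at the origin are the maps $x\mapsto\chi\cup{\rm loc}_wx\in H^2(E_w,\bar V)$ on $\cS$, with $\chi$ ramified at $w$. They vanish exactly when the localization does. So $b,c$ are nonzero at the origin, while $b',c'$ vanish there. Expanding the determinant, we find that $D_{Q_2}$ has order $s+1$. Up to a nonzero scalar its initial form is
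\begin{equation}\label{init}
Y\cdot\Xi,\qquad\text{where}\quad\Xi|_{Y=0}=\tau\cdot c(0)\,{\rm adj}(X)\,b(0)\neq0 .
\end{equation}

Now set $Y=0$ in $D_{Q_2}=\theta^\circ_{Q_2}\delta_{Q_2}$. The left side becomes $PP'D_{Q_1}$, which is nonzero. Before reduction modulo $\lam$, $\theta_{Q_2}|_{Y=0}$ is $\theta_{Q_1}$ times the two inverse Euler factors at $q$, and these reduce to $PP'$ up to a unit. Hence, up to units,
\[\theta^\circ_{Q_2}|_{Y=0}=PP',\qquad\delta_{Q_2}|_{Y=0}=D_{Q_1}.\]
So the orders of $\theta^\circ_{Q_2}$ and $\delta_{Q_2}$ are at most $2$ and $s$. Their sum is $s+1$, so one of the two bounds is attained. The initial form of that factor is prime to $Y$, so it divides $\Xi$. Its restriction to $Y=0$ is a scalar times $\tau^2$ or $\det X$. But neither of these divides $\Xi|_{Y=0}$, by \eqref{init}. This contradiction proves the claim.

By \eqref{res}, $\delta_{Q\sqcup Q_1}$ restricts to a unit multiple of $\delta_{Q_1}$, so it is a unit. Restricting instead to the variables of $Q$, we see that $\theta_Q$ is $D_Q$ times a unit and a power of $\lam$. Since $\theta_Q(0)$ is a unit, $D_Q(0)\neq0$. Both assertions follow.
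\end{proof}

\begin{proof}[Proof of Theorem A]
For a power series $g$, let $\mathfrak c_i(g)$ be the fractional ideal generated by its coefficients of degree $\leq i$. It does not change when $g$ is multiplied by a unit, or under changes of variables fixing the origin. Let $Q$ be a system of type $0$. The elementary divisors of $A_Q(0)$ are $\lam^{d_1},\dots,\lam^{d_s}$. The coefficients of degree $\leq i$ of $D_Q$ are combinations of minors of $A_Q(0)$ of size at least $s-i$. So Theorem \ref{T:main} gives
\[\mathfrak c_i(\theta_Q)\subset\lam^{-(d_1+\dots+d_i)}\bO .\]
If $Q$ satisfies (a), the entries of $A_Q-A_Q(0)$ are part of a system of coordinates. Then all these minors occur as coefficients, and equality holds. A monomial of degree $\leq i$ involves at most $i$ variables. So by \eqref{res}, equality also holds for a subsystem with at most $i$ primes.

It follows that $\partial_i(N)=-(d_1+\dots+d_i)$ for $\mathcal U$-almost all $N$. As $\mathcal U$ was arbitrary, this holds for all large $N$.
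\end{proof}

\begin{rem}\label{R:ex}
Let $E$ be imaginary quadratic. Let $f,g$ be non-CM newforms of trivial character and the same even weight $\geq4$, such that $g$ is not a twist of a conjugate of $f$. Using \cite{NT2}, put
\[\Pi_1={\rm Sym}^{a-1}f_E\ot\chi_1,\qquad\Pi_2={\rm Sym}^{a-2}g_E\ot\chi_2 .\]
Here the $\chi_i$ are conjugate self-dual characters, of type $(z/\bar z)^{1/2}$ on the factor of even rank and of finite order on the other. Then \eqref{I} holds. Suppose that $\chi_1/\chi_2$ has order $m>2a$ on inertia at a split prime not dividing the levels. Then (1)--(3) hold for all large $p\equiv1\bmod m$ which split in $E$, whether or not $f$ and $g$ are ordinary.

Indeed, the joint residual image contains ${\rm SL}_2(\F_p)^2$ by \cite{Lo}, and inertia supplies a scalar $\zeta\in\F_p^\times$ of order $m$. This scalar separates $\bar V,\bar V(1)$ from their duals. The determinant on inertia at $p$ separates each module from its Tate twist. For $\gamma_0$ take a generic diagonal element. For $\gamma_1$, multiply the scalar by an element which is ${\rm diag}(\zeta^{-1},\zeta)$ in the factor with odd symmetric power and generic in the other.
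\end{rem}

\begin{thebibliography}{LTXZZ}
\bibitem[AK]{AK} M. Agarwal and K. Klosin, \emph{Yoshida lifts and the Bloch--Kato conjecture for the convolution $L$-function}, J. Number Theory 133 (2013).
\bibitem[Ba]{Ba} E. M. Baruch, \emph{Local factors attached to representations of $p$-adic groups and strong multiplicity one}, thesis, Yale University, 1995.
\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BCZ]{BCZ} R. Beuzart-Plessis, P.-H. Chaudouard and M. Zydor, \emph{The global Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math. IH\'ES 135 (2022).
\bibitem[BDSP]{BDSP} S. B\"ocherer, N. Dummigan and R. Schulze-Pillot, \emph{Yoshida lifts and Selmer groups}, J. Math. Soc. Japan 64 (2012).
\bibitem[Ca]{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
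\bibitem[CZ]{CZ} R. Chen and J. Zou, \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, J. Eur. Math. Soc. 27 (2025).
\bibitem[GL]{GL} H. Grobner and J. Lin, \emph{Special values of $L$-functions and the refined Gan--Gross--Prasad conjecture}, Amer. J. Math. 143 (2021).
\bibitem[HN]{HN} M.-L. Hsieh and K. Namikawa, \emph{Bessel periods and the non-vanishing of Yoshida lifts modulo a prime}, Math. Z. 285 (2017).
\bibitem[HP]{HP} M.-L. Hsieh and B. Palvannan, \emph{On the congruence ideal associated to $p$-adic families of Yoshida lifts}, arXiv:2505.09975.
\bibitem[HT]{HT} H. Hida and J. Tilouine, \emph{Anti-cyclotomic Katz $p$-adic $L$-functions and congruence modules}, Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993).
\bibitem[Ki]{Ki} C.-H. Kim, \emph{The structure of Selmer groups and the Iwasawa main conjecture for elliptic curves}, arXiv:2203.12159.
\bibitem[Km]{Km} A. Kumar, \emph{Horizontal Iwasawa theory and applications}, arXiv:2612.08228.
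\bibitem[KMSW]{KMSW} T. Kaletha, A. Minguez, S. W. Shin and P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
\bibitem[KN]{KN} D. Kriz and A. C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.
\bibitem[Ku]{Ku} M. Kurihara, \emph{Refined Iwasawa theory for $p$-adic representations and the structure of Selmer groups}, M\"unster J. Math. 7 (2014).
\bibitem[Li]{Li} T. Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem[Lo]{Lo} D. Loeffler, \emph{Images of adelic Galois representations for modular forms}, Glasg. Math. J. 59 (2017).
\bibitem[LTXZZ]{LTXZZ} Y. Liu, Y. Tian, L. Xiao, W. Zhang and X. Zhu, \emph{On the Beilinson--Bloch--Kato conjecture for Rankin--Selberg motives}, Invent. Math. 228 (2022).
\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
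\bibitem[NT1]{NT1} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[NT2]{NT2} J. Newton and J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES 134 (2021).
\bibitem[Op]{Op} OpenAI, \emph{Exact Birch--Swinnerton-Dyer formula from low Selmer corank}, preprint, 2026, github.com/openai/math.
\bibitem[Pr]{Pr} D. Prasad, \emph{Relating invariant linear form and local epsilon factors via global methods}, Duke Math. J. 138 (2007).
\bibitem[Ra]{Ra} A. Raghuram, \emph{Critical values of Rankin--Selberg $L$-functions for $\GL_n\times\GL_{n-1}$ and the symmetric cube $L$-functions for $\GL_2$}, Forum Math. 28 (2016).
\bibitem[Ro]{Ro} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. 466, Springer, 1975.
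\bibitem[Sm]{Sm} A. Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.
\bibitem[Su]{Su} B. Sun, \emph{The nonvanishing hypothesis at infinity for Rankin--Selberg convolutions}, J. Amer. Math. Soc. 30 (2017).
\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem[Sw]{Sw} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.
\bibitem[Th]{Th} J. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, Pure Appl. Math. Q. 18 (2022).
\bibitem[Ur]{Ur} E. Urban, \emph{On Euler systems for adjoint Hilbert modular Galois representations}, J. Th\'eor. Nombres Bordeaux 33 (2021).
\bibitem[Wa]{Wa} X. Wan, \emph{Iwasawa theory for ${\rm U}(r,s)$, Bloch--Kato conjecture and functional equation}, arXiv:1908.07205.
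\bibitem[Zh]{Zh} W. Zhang, \emph{Automorphic period and the central value of Rankin--Selberg $L$-function}, J. Amer. Math. Soc. 27 (2014).
\end{thebibliography}
\end{document}
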